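\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\Och}{\Omega^{ch}}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Simple Vertex Algebras Arising From Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite real reflection group $\Gamma$ acting on $\h$, we study the sections of the chiral de Rham complex on $\h/\Gamma$ that are killed by the residues of the differentials of the linear coordinates. They form a simple, strongly finitely generated, quasi-lisse vertex algebra with $N=4$ supersymmetry, as predicted by Bonetti, Meneghelli and Rastelli. Its associated variety is $(\h\oplus\h^*)/\Gamma$, up to normalization if $\Gamma$ has a factor of type $H_4$. When $\Gamma$ is the Weyl group of a semisimple Lie algebra $\g$, we prove that it is the chiral algebra of $\mathcal N=4$ super Yang-Mills theory with gauge algebra $\g$. Hence this chiral algebra satisfies the Higgs branch conjecture and is invariant under Langlands duality, for every $\g$.
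\end{abstract}

\maketitle

\section{Introduction}

Malikov, Schechtman and Vaintrob \cite{MSV} attached to every smooth variety a sheaf of vertex algebras $\Och$, the chiral de Rham complex. Its global sections have been described for projective spaces \cite{MS}, compact Ricci-flat K\"ahler manifolds \cite{LiS} and closed curves \cite{SX}. When a discrete group acts, one can take invariant sections and prescribe their behaviour at the boundary. For a congruence subgroup, the invariant sections on the upper half plane that are holomorphic at the cusps have finite-dimensional weight spaces \cite{D}, but they do not form a simple algebra. Dai and Song \cite{DS} obtained a simple algebra by allowing poles, at the price of infinite-dimensional weight spaces. In this paper we find, for reflection groups, a condition along the mirrors that gives simplicity and finiteness together.

The resulting algebras were predicted by the 4D/2D correspondence \cite{BLL}, which assigns a vertex algebra to each four-dimensional $\mathcal N=2$ superconformal field theory. For $\mathcal N=4$ super Yang-Mills theory with semisimple gauge algebra $\g$, this is the relative BRST cohomology of the $\beta\gamma$ system on $\g$,
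\[
\mathbf V(\g)=H^{\frac\infty2+\bullet}\big(\widehat\g,\g;\mathcal D^{ch}(\g)\big).
\]
The Higgs branch conjecture of Beem and Rastelli \cite{BR} says here that the associated variety is $(\h\oplus\h^*)/\Gamma$, where $\Gamma$ is the Weyl group. Electric-magnetic duality predicts that $\mathbf V(\g)$ does not change when $\g$ is replaced by its Langlands dual. Bonetti, Meneghelli and Rastelli \cite{BMR} conjectured more: every reflection group of rank $n$ should give a simple vertex algebra with this associated variety, realized inside $n$ copies of the $\beta\gamma bc$ system, with $N=4$ supersymmetry if the group is real, and equal to $\mathbf V(\g)$ if it is a Weyl group.

The realization in type $A_1$ is due to Adamovi\'c \cite{A}, and further examples of low rank are computed in \cite{BMR}. For symmetric groups, Arakawa, Kuwabara and M\"oller \cite{AKM} used the Hilbert scheme of points to construct an algebra with the predicted variety and free field realization. Arakawa, Dai and Song \cite{ADS} recently proved the Higgs branch conjecture for classical groups with matter in the defining representation, by restriction to the locus where the group acts freely. The adjoint action has no such locus, and $(\h\oplus\h^*)/\Gamma$ usually has no symplectic resolution.

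Let $\Gamma$ be a finite real reflection group, acting on the complexification $\h$ of a Euclidean space with orthonormal coordinates $x^1,\dots,x^n$. The quotient $Y=\h/\Gamma$ is an affine space, whose coordinates $b^1,\dots,b^n$ are invariants of degrees $d_1,\dots,d_n$. Thus $\Och(Y)$ is the $\beta\gamma bc$ system of rank $n$. The complement $\h^\circ$ of the mirrors is \'etale over $Y$, so $\Och(Y)\subset\Och(\h^\circ)$. We define
\begin{equation}\label{def}
\W_\Gamma:=\{v\in\Och(Y)\mid (dx^i)_{(0)}v=0\text{ for } i=1,\dots,n\}.
\end{equation}
Our first result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a finite real reflection group with $\h^\Gamma=0$.
\begin{enumerate}
\item $\W_\Gamma$ is generated by $b^1,\dots,b^n$ and a small $N=4$ superconformal algebra of central charge $-3\sum_i(2d_i-1)$. Its weights lie in $\frac12\mathbb Z_{\ge0}$, its weight spaces are finite-dimensional, and its weight zero space is $\C1$.
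\item $\W_\Gamma$ is simple and strongly finitely generated.
\item $\W_\Gamma$ is quasi-lisse, and there is a finite bijective Poisson morphism from $(\h\oplus\h^*)/\Gamma$ onto its associated variety. This is an isomorphism if $\Gamma$ has no factor of type $H_4$.
\end{enumerate}
\end{theorem}

The second result computes the BRST cohomology in all degrees.

\begin{theorem}\label{brst}
For any semisimple Lie algebra $\g$ with Weyl group $\Gamma$, there is an isomorphism of vertex algebras $\mathbf V(\g)\cong\W_\Gamma$ preserving the $N=4$ structures.
\end{theorem}

\begin{cor}
For any semisimple $\g$, the algebra $\mathbf V(\g)$ is strongly finitely generated and quasi-lisse, with associated variety $(\h\oplus\h^*)/\Gamma$. It embeds in $\operatorname{rank}\g$ copies of the $\beta\gamma bc$ system, and $\mathbf V(\g)\cong\mathbf V({}^L\g)$. In particular $\mathbf V(\mathfrak{so}_{2n+1})\cong\mathbf V(\mathfrak{sp}_{2n})$.
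\end{cor}

We do not know whether the associated variety is normal in type $H_4$. We also leave aside the parts of \cite{BMR} on non-real reflection groups, minimal strong generators and the $R$-filtration.

Our proof uses the theorem of Adamovi\'c along each mirror, and in rank one the operator in (\ref{def}) is his screening operator. Free fields on an open part of the Higgs branch, including symplectic fermions, appear in \cite{BeMR}. Theorem \ref{brst} can be viewed as a chiral version of Harish-Chandra's radial part map and of its surjectivity \cite{LS}. Note that the orbifold of the free fields on $\h$ has central charge $-3n$, so finiteness theorems for orbifolds, such as \cite{R}, do not produce the algebras $\W_\Gamma$.

The paper is organized as follows. In Section \ref{s2} we fix notation and localize $\W_\Gamma$ over $Y$. In Section \ref{s3} we construct the $N=4$ algebra. In Section \ref{s4} we prove simplicity and strong finite generation. In Section \ref{s5} we study the associated variety. In Section \ref{s6} we prove Theorem \ref{brst} and complete the proof of Theorem \ref{main}.

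\section{Chiral De Rham Complex on $\h/\Gamma$}\label{s2}

In this section we recall the chiral de Rham complex and compare $\W_\Gamma$ with the algebras attached to stabilizers. Vertex algebras are superalgebras over $\C$, with translation operator $\partial$, and repeated indices are summed. We write $C_2(V)=V_{(-2)}V$ and $R_V=V/C_2(V)$. The associated variety is $X_V=\operatorname{Spec}(R_V)_{\rm red}$. A strongly finitely generated $V$ is quasi-lisse if $X_V$ has finitely many symplectic leaves \cite{AK}. In Sections \ref{s2} and \ref{s3} we allow $\h^\Gamma\neq0$.

\subsection{Two systems of coordinates}

Let $U$ be an affine variety with \'etale coordinates $b^i$. As a vector space, $\Och(U)$ is the polynomial superalgebra over $\cO(U)$ in the even variables $a_{i,-m},b^i_{-m}$ and the odd variables $\psi_{i,-m},\phi^i_{1-m}$, for $m\ge1$. The modes satisfy
\[
[a_{i,m},b^j_l]=[\psi_{i,m},\phi^j_l]=\delta_{ij}\delta_{m+l,0},
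\]
where $b^i_0$ is multiplication by $b^i$. The field of $g\in\cO(U)$ is the Taylor expansion of $g(b(z))$ around $b_0$. Put
\[
\omega=(b^i_{-1}a_{i,-1}+\phi^i_{-1}\psi_{i,-1})1,\quad J=\phi^i_0\psi_{i,-1}1,\quad Q=a_{i,-1}\phi^i_01,\quad G=\psi_{i,-1}b^i_{-1}1 .
\]
Then
\begin{equation}\label{QG}
Q(z)G(w)\sim\frac{n}{(z-w)^3}+\frac{J(w)}{(z-w)^2}+\frac{\omega(w)}{z-w}.
\end{equation}
The differential $d=Q_{(0)}$ satisfies $db^i=\phi^i$, $d\psi_i=a_i$ and $dJ=-Q$. By \cite{MSV}, $\omega$, $G$, $d$, the fermion number $J_{(0)}$, and the section $\iota_\xi=\psi_{i,-1}\xi^i$ attached to a vector field $\xi$ do not depend on the coordinates. We call the eigenvalue of $\omega_{(1)}$ the \emph{degree}, and write $u_m=u_{(m+r-1)}$ if $u$ has degree $r$. The vectors of degree zero are the differential forms.

From now on $b,a,\phi,\psi,J,Q$ refer to the coordinates on $Y$. The generators of $\Och(\h^\circ)$ in the linear coordinates are denoted by $x^i,p_i,\theta^i,\eta_i$. Since $\theta^i_{(0)}=\partial/\partial\eta_{i,-1}$, we have
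\[
\W_\Gamma=\Och(Y)\cap\cS,
\]
where $\cS=\cS(\h^\circ)$ is the vertex algebra of sections not involving the variables $\eta_{i,-1}$. It is generated by $\cO(\h^\circ)$, $p_i$, $\theta^i$ and $\chi_i=\partial\eta_i$, and its defining nontrivial OPEs are
\begin{equation}\label{Sope}
p_i(z)g(w)\sim\frac{(\partial_ig)(w)}{z-w},\qquad \theta^i(z)\chi_j(w)\sim\frac{\delta_{ij}}{(z-w)^2}.
\end{equation}
It has an automorphism $\rho$ that fixes the functions and the $p_i$, with $\rho\theta^i=\chi_i$ and $\rho\chi_i=-\theta^i$.

Clearly $\W_\Gamma$ contains the differential forms on $Y$, and $\W_{\Gamma_1\times\Gamma_2}=\W_{\Gamma_1}\otimes\W_{\Gamma_2}$. For the trivial group we get the free field algebra $\cS(\h)$ generated by $x^i,p_i,\theta^i,\chi_i$.

\subsection{Localization}

Let $\Gamma'$ be the stabilizer of a point of $\h$. It is a reflection group. Let $U\subset Y'=\h/\Gamma'$ be the complement of the images of those mirrors of $\Gamma$ that are not mirrors of $\Gamma'$. Then $U$ is affine, and the maps $\h^\circ\to U\to Y$ are \'etale. Put $\W(U)=\Och(U)\cap\cS$.

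\begin{lemma}\label{loc}
Let $\cO(Y)$ act through the operators $b^i_0$. Then
\[
\W(U)=\cO(U)\otimes_{\cO(Y)}\W_\Gamma,\qquad R_{\W(U)}=\cO(U)\otimes_{\cO(Y)}R_{\W_\Gamma}.
\]
The same holds with $Y',\Gamma'$ in place of $Y,\Gamma$.
\end{lemma}

\noindent{\it Proof:} The operators $\theta^i_{(0)}$ involve only modes of $b$ and $\phi$, so they are $\cO(Y)$-linear, and their joint kernel commutes with flat base change. The fibre product $U\times_Y\h^\circ$ is a disjoint union of copies of $\h^\circ$, and $\Gamma$ preserves the span of the $\theta^i$. This gives the first equality.

Put $I=\cO(U)\otimes C_2(\W_\Gamma)\subset\W(U)$. We must show that $I=C_2(\W(U))$. Let $g\in\cO(U)$. In the Taylor expansions of $g_{(-1)}-g$, and of $g_{(-m)}$ for $m\ge2$, every term contains some $b^i_{-l}$ with $l>0$. So these operators map $\W(U)$ into $I\cap C_2(\W(U))$. In particular $I\subset C_2(\W(U))$. Every term of $g_{(-1)}-g$ also contains some $b^i_l$ with $l>0$. By induction on the number of variables $a$, the vectors $g_{(-1)}u$ with $u\in\W_\Gamma$ therefore span $\W(U)$.

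Now consider the vectors $u\in\W(U)$ such that $u_{(-1)}I\subset I$ and $u_{(-m)}\W(U)\subset I$ for all $m\ge2$. They are closed under normally ordered products, and we have seen that they include $\cO(U)$. They also include $\W_\Gamma$. Indeed, for $u\in\W_\Gamma$ the operator $u_{(-m)}\circ g$ is an $\cO(U)$-linear combination of $u_{(-m)}$ and its iterated commutators with the $b^i_0$, and these commutators are sums of modes $u'_{(-l)}$ with $u'\in\W_\Gamma$ and $l>m$. So all of $\W(U)$ has this property, and $C_2(\W(U))\subset I$. The proof for $Y'$ is the same. \qed

\section{The $N=4$ Superconformal Structure}\label{s3}

In this section we write down a chiral Laplacian in $\W_\Gamma$. We use it to bound the weights and to construct the $N=4$ algebra.

\subsection{The chiral Laplacian}

The Jacobian $\delta=\det(\partial_jb^i)$ is a product of linear forms defining the mirrors. It is harmonic, of degree $\sum_i(d_i-1)$. We will use the derivatives $\kappa_i$, $\kappa_{ij}$ and $\partial\kappa=x^i_{-1}\kappa_i$ of $\kappa=\log\delta$. For a vector field $\xi=\xi^i\partial_i$ put $D_\xi=\eta_{i,-2}\xi^i\in\cS$, and define
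\begin{equation}\label{F}
F=-\tfrac12p_{i,-1}p_{i,-1}1+p_{i,-2}\kappa_i+\theta^j_0\eta_{i,-2}\kappa_{ij}\in\cS .
\end{equation}

\begin{prop}\label{regular}
We have $F\in\W_\Gamma$, and $D_\xi\in\W_\Gamma$ for any $\Gamma$-invariant polynomial vector field $\xi$.
\end{prop}

\noindent{\it Proof:} We have $F=-d\Theta$, where $\Theta=\frac12\eta_{i,-1}p_{i,-1}1-D_{\nabla\kappa}$. So it suffices to show that $\Theta$ and $D_\xi$ belong to $\Och(Y)$. Both are $\Gamma$-invariant, so in the coordinates $b^i$ their coefficients are functions on $Y^\circ=\h^\circ/\Gamma$. We must exclude poles along the image of the mirror of each reflection $s$. The map $\h/\langle s\rangle\to Y$ is \'etale at the generic point of that mirror. Hence we may work on $\h/\langle s\rangle$, with coordinates $b=x^2/2,t^2,\dots,t^n$, where $x,t^j$ are orthonormal and the mirror is $x=0$.

In the first variable we have $\eta=\psi_{-1}x$ and $p=d\eta=a_{-1}x+\phi_0\psi_{-1}x^{-1}$. Using $\eta_l=\sum_m\psi_mx_{l-m}$ and $dx/db=x^{-1}$, we find
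\begin{align*}
\eta_{-2}x&=2\psi_{-2}b+\psi_{-1}b_{-1}1,\\
\eta_{-2}x^{-1}&=\psi_{-2}1+\psi_{-1}b_{-1}x^{-2},\\
\eta_{-1}p&=2\psi_{-1}a_{-1}b+2\psi_{-1}b_{-1}x^{-2}-\psi_{-2}1 .
\end{align*}
An $s$-invariant vector field $\zeta$ without a pole along the mirror has the form $g\,x\partial_x+g^j\partial_{t^j}$, with $g,g^j$ invariant and without poles there. By the first formula $D_\zeta$ has no pole. This applies to $\xi$ and to $\nabla\log(\delta/x)$. The terms of $\Theta$ in the variables $t^j$ are regular, and what remains of $\Theta$ is
\begin{equation}\label{rankone}
\tfrac12\eta_{-1}p-\eta_{-2}x^{-1}=\psi_{-1}a_{-1}b-\tfrac32\psi_{-2}1 .
\end{equation}
This has no pole either. \qed

Let $\epsilon=x^i\partial_i=\sum_i d_ib^i\partial/\partial b^i$ be the Euler vector field. Expanding $\phi^i(z)\psi_i(w)$ in the linear coordinates gives $J=\theta^i_0\eta_{i,-1}1+\partial\kappa$. Each of the following vectors is written once as an element of $\Och(Y)$ and once as an element of $\cS$, so it lies in $\W_\Gamma$:
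\begin{equation}\label{fields}
\begin{aligned}
H&=d\iota_\epsilon-J=p_{i,-1}x^i-\partial\kappa,\\
T&=\omega-\tfrac12\partial(d\iota_\epsilon+J)=\tfrac12(x^i_{-1}p_{i,-1}1-p_{i,-2}x^i)-\theta^i_0\eta_{i,-2}1-\tfrac12\partial^2\kappa,\\
G^-&=Q=p_{i,-1}\theta^i_01-\partial(\theta^i_0\kappa_i),\\
\tilde G^+&=\partial\iota_\epsilon-G=D_\epsilon .
\end{aligned}
\end{equation}
We also put $E=\frac12x^ix^i$, $G^+=dE$ and $\tilde G^-=-F_{(0)}\tilde G^+$.

The vector $T$ is the standard conformal vector of the $\beta\gamma bc$ system for which $b^i$ and $\phi^i$ have weights $d_i/2$ and $(d_i+1)/2$. Its central charge is $6k$, where
\[
k=-\tfrac12\sum_i(2d_i-1).
\]
We call the eigenvalues $h$ of $T_{(1)}$ and $q$ of $H_{(0)}$ the \emph{weight} and the \emph{charge}. The pair $(h,q)$ equals $(\frac12,1)$ for $x^i$, $(\frac12,-1)$ for $p_i$, and $(1,0)$ for $\theta^i$ and $\chi_i$.

\subsection{Symbols}

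The \emph{order} of a vector in $\cS$ is its total degree as a polynomial in the variables $p_{i,-m},\eta_{i,-m}$. Its \emph{symbol} is its component of highest order. By (\ref{F}), $F_{(0)}$ raises the order by at most one, and the part that does so is
\begin{equation}\label{sym}
-\sum_{l\ge0}p_{i,-1-l}\frac{\partial}{\partial x^i_{-l}} .
\end{equation}

We need the following theorem of Adamovi\'c \cite{A} (see also \cite{ACGY}). In the $\beta\gamma bc$ system of rank one, the kernel of $\operatorname{Res}_zb(z)^{-1/2}\phi(z)$ is the simple small $N=4$ algebra of central charge $-9$. Its $\mathfrak{sl}_2$ currents are
\[
b,\qquad 2a_{-1}b+J,\qquad -a_{-1}^2b-a_{-1}J+\tfrac32a_{-2}1 .
\]
By (\ref{rankone}) these are our $E,H,F$. In particular $F_{(0)}$ is locally nilpotent on $\W_{A_1}$.

\begin{prop}\label{poly}
The symbol of any vector in $\W_\Gamma$ has coefficients in $\cO(\h)$. Consequently the weight spaces of $\W_\Gamma$ are finite-dimensional, and the weight zero space is $\C1$. A nonzero vector of weight $h$ and charge $q$ satisfies $|q|\le2h$, and $|q|\le2h-2$ if it is odd.
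\end{prop}

\noindent{\it Proof:} Consider first type $A_1$. Suppose that a symbol has leading pole $cx^{-m}$, with $m>0$ and $c\ne0$ a polynomial in the other variables. The $j$-th power of (\ref{sym}) takes it to an expression with leading pole $m(m+1)\cdots(m+j-1)p_{-1}^jcx^{-m-j}$. This contradicts local nilpotence.

For a single reflection $s$ we have $\W_{\langle s\rangle}=\W_{A_1}\otimes\cS(\h^s)$, so the assertion holds there too. Now let $v\in\W_\Gamma$, and apply Lemma \ref{loc} with $\Gamma'=\langle s\rangle$. There is $g\in\cO(Y')$, not vanishing identically on the mirror of $s$, such that $gv\in\W_{\langle s\rangle}$. On symbols $g$ acts by multiplication. So the symbol of $v$ has no pole along this mirror, and $s$ was arbitrary. The other assertions follow from the weights and charges of $x^i,p_i,\theta^i,\chi_i$. \qed

\begin{prop}\label{n4}
The vectors $T,E,H,F,G^\pm,\tilde G^\pm$ satisfy the OPEs of the small $N=4$ superconformal algebra of central charge $6k$. Moreover $\tilde G^\pm=\rho G^\pm$.
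\end{prop}

\noindent{\it Proof:} Since $x^i_m=-\partial/\partial p_{i,-m}$ for $m>0$, formula (\ref{F}) gives
\[
E_{(0)}F=H,\qquad E_{(1)}F=-\tfrac n2-x^i\kappa_i=k .
\]
In the coordinates of $Y$ we get $H_{(1)}H=\sum_i((d_i-1)^2-d_i^2)=2k$. By Proposition \ref{poly}, $F_{(m)}F=0$ for $m\ge0$, and $H_{(1)}$ and $T_{(2)}$ kill $E$ and $F$. Thus $E,H,F$ are primary $\mathfrak{sl}_2$ currents of level $k$.

The bound for odd vectors shows that $G^+$ is the highest weight vector of a doublet, which is primary for $T$ and for the currents. Applying $d$ to $E_{(0)}F=H$ gives $G^+_{(0)}F=Q$, that is, $G^-=-F_{(0)}G^+$. The OPEs among $G^+=dE$ and $G^-=Q$ are regular, because $d^2=0$ and degrees are nonnegative.

The automorphism $\rho$ fixes $E,H,T$, and it fixes $F$ because $\kappa_{ij}$ is symmetric. It takes $G^+$ to $\tilde G^+$, and hence $G^-$ to $\tilde G^-$. So the same assertions hold for $\tilde G^\pm$. Finally (\ref{Sope}), (\ref{QG}) and $Q_{(1)}\iota_\epsilon=\sum_id_i$ give
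\begin{align*}
G^+(z)\tilde G^+(w)&\sim\frac{2E(w)}{(z-w)^2}+\frac{\partial E(w)}{z-w},\\
G^-(z)\tilde G^+(w)&\sim\frac{-2k}{(z-w)^3}+\frac{H(w)}{(z-w)^2}+\frac{\frac12\partial H(w)-T(w)}{z-w}.
\end{align*}
The two remaining OPEs are obtained by applying $F_{(0)}$. \qed

\section{Simplicity and Finite Generation of $\W_\Gamma$}\label{s4}

In this section we assume $\h^\Gamma=0$ and prove parts (1) and (2) of Theorem \ref{main}. Both rest on one system of linear equations, which reduces questions about infinitely many modes to a Noetherian ring.

\subsection{A finiteness lemma}

Let $\mathcal A\subset\W_\Gamma$ be the subalgebra generated by the $N=4$ algebra and the $b^i$. It contains
\[
\phi^i=G^-_{(0)}b^i,\qquad D_i:=D_{\nabla b^i}=\tilde G^-_{(0)}b^i,\qquad K_i:=-F_{(0)}b^i .
\]
The matrix $g^{ij}=\partial_lb^i\,\partial_lb^j$ has determinant $\delta^2$, so it is invertible on $Y^\circ$. The vector $K_i$ has degree one and fermion number zero, and $K_{i(0)}$ acts on functions as $\nabla b^i$ by (\ref{sym}). Hence
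\begin{equation}\label{KD}
K_i=a_{j,-1}g^{ij}+\psi_{j,-1}\phi^l_0\alpha^{ij}_l+b^j_{-1}\beta^i_j,\qquad
D_i=\psi_{j,-2}g^{ij}+\psi_{j,-1}b^l_{-1}\gamma^{ij}_l,
\end{equation}
with coefficients in $\cO(Y)$. For $M\ge0$, let $\mathcal K_M\subset\Och(Y^\circ)$ be the joint kernel of all $b^i_m,\phi^i_m,K_{i,m},D_{i,m}$ with $m>M$.

\begin{lemma}\label{noeth}
\begin{enumerate}
\item $\mathcal K_0$ consists of differential forms.
\item Any family of modes of elements of $\Och(Y)$ has a finite subfamily with the same joint kernel on $\mathcal K_M$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof:} Let $\mathbf a_l$ be the column of the $2n$ operators $a_{i,l},\psi_{i,l}$. Let $\Omega_M\subset\Och(Y^\circ)$ consist of the vectors not involving the variables $\mathbf a_l$ with $l<-M$. It contains $\mathcal K_M$. The supercommutative ring
\[
\widehat\cO=\cO(Y^\circ)[b^i_{-m},\phi^i_{1-m}\mid m\ge1][[b^i_m,\phi^i_m\mid1\le m\le M]]
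\]
acts on $\Omega_M$, and each vector is killed by a power of the ideal $\mathfrak i$ generated by the power series variables. Let $\mathcal D$ be the ring of differential operators obtained by adjoining to $\widehat\cO$ the partial derivatives $a_{i,l},\psi_{i,l}$ with $|l|\le M$. It also acts on $\Omega_M$.

Let $v\in\mathcal K_M$. In the equations $K_{i,m}v=D_{i,m}v=0$, set the variables $\mathbf a_l$ with $l<-M$ to zero. By (\ref{KD}) we obtain
\begin{equation}\label{system}
\sum_{l>M}\mathsf C_{ml}\,\mathbf a_lv=\mathsf R_mv\qquad(m>M),
\end{equation}
where $\mathsf C_{ml}$ is a square matrix over $\widehat\cO$, $\mathsf R_m$ is a column over $\mathcal D$, and neither depends on $v$. The entries of $\mathsf C_{ml}$ are linear combinations of the modes of index $m-l$ of finitely many fixed polynomials in $b,\partial b,\phi$. On $\Omega_M$, such a mode lies in $\mathfrak i$ if its index is positive, and vanishes if its index is large. Hence $\mathsf C=(\mathsf C_{ml})$ has finitely many nonzero entries in each column. For the same reason $\mathsf R_m=0$ for large $m$, and all $\mathsf R_m$ vanish if $M=0$.

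Write $\mathsf C=\mathsf C'+\mathsf C''$, where $\mathsf C'$ is obtained by setting the power series variables to zero. Then $\mathsf C''$ has entries in $\mathfrak i$, $\mathsf C'_{ml}=0$ for $l<m$, and
\[
\mathsf C'_{mm}=\begin{pmatrix}(g^{ij})&*\\0&-(m+1)(g^{ij})\end{pmatrix}.
\]
So $\mathsf C'$ has a block upper triangular inverse. Only finitely many $\mathbf a_lv$ are nonzero, and they are killed by a power of $\mathfrak i$. Iterating (\ref{system}) therefore gives
\[
(\mathbf a_lv)_{l>M}=\sum_{j\ge0}(-\mathsf C'^{-1}\mathsf C'')^j\,\mathsf C'^{-1}(\mathsf R_mv)_{m>M},
\]
and the series of matrices converges $\mathfrak i$-adically in each entry. For $M=0$ the right side vanishes, which proves (1).

In general we conclude that each entry of $\mathbf a_l$, $l>M$, agrees on $\mathcal K_M$ with an element of $\mathcal D$. Since $[\mathbf a_l,\mathcal D]\subset\mathcal D$, induction shows the same for any product of such entries and elements of $\mathcal D$.

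Let $\pi$ be the map that sets $b^i_{-l},\phi^i_{-l}$ to zero for $l>M$, and let $\overline{\mathcal D}$ be the corresponding quotient of $\mathcal D$. It acts on $\pi(\Omega_M)$. It is left Noetherian, because its associated graded ring for the order of differential operators is supercommutative and finitely generated over a Noetherian power series ring.

Let $u\in\Och(Y)$, and fix a monomial in the variables of index less than $-M$. Only finitely many normally ordered terms of $u_{(m)}$ contribute to its coefficient in $u_{(m)}v$, since these terms have bounded length and bounded total index. So this coefficient has the form $\pi(Av)$, where $A$ is a finite sum of products as above. On $\mathcal K_M$ it equals $\overline A\pi(v)$ for some $\overline A\in\overline{\mathcal D}$. Thus, for $v\in\mathcal K_M$, the equation $u_{(m)}v=0$ says that $\pi(v)$ is killed by a certain left ideal of $\overline{\mathcal D}$. Any sum of left ideals equals a finite subsum, and (2) follows. \qed

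\subsection{Simplicity}

\begin{lemma}\label{vacuum}
A nonzero $\mathcal A$-submodule $N\subset\Och(Y^\circ)$ contains a nonzero element of $\cO(Y^\circ)$. If it contains a nonzero element of $\cO(Y)$, then it contains $1$.
\end{lemma}

\noindent{\it Proof:} Take $0\ne v\in N$ whose top component has the smallest possible degree. Then $v\in\mathcal K_0$, so $v$ is a differential form. On forms $D_{i,0}=-g^{ij}\psi_{j,0}$, and a suitable product of these contractions takes $v$ to a nonzero function.

The ideal $N\cap\cO(Y)$ is graded by $H_{(0)}$ and stable under $F_{(1)}$. Since $\delta$ is harmonic, (\ref{F}) gives
\[
F_{(1)}g=-\tfrac12\nabla^2g-\kappa_i\partial_ig=-\tfrac12\delta^{-1}\nabla^2(\delta g).
\]
Let $g\ne0$ be a homogeneous polynomial of degree $r$ in this ideal, and let $\bar g\in\cO(Y)$ be its complex conjugate. The $r$-fold commutator of $\frac12\nabla^2$ with $\bar g$ is $r!\,\bar g(\nabla)$. So $N$ contains the constant $\delta^{-1}\bar g(\nabla)(\delta g)$. For the Hermitian product on $\cO(\h)$ in which $\partial_i$ is adjoint to $x^i$, the product of $\bar g(\nabla)(\delta g)$ with $\delta$ is $\|\delta g\|^2$. So this constant is nonzero. \qed

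Lemma \ref{vacuum} shows that $\W_\Gamma$ is simple. Write $L_m=T_{(m+1)}$.

\begin{lemma}\label{form}
The operator $L_1$ kills the weight one space, and $\W_\Gamma$ has a nondegenerate invariant bilinear form with $(1,1)=1$.
\end{lemma}

\noindent{\it Proof:} The operator $L_1$ maps the weight one space to $\C1$ and commutes with $\mathfrak{sl}_2$. So it suffices to exclude an even $\mathfrak{sl}_2$-invariant vector of weight one. By Proposition \ref{poly} and (\ref{sym}), its symbol would be $A_{ij}p_{i,-1}x^j$ for a nonzero $\Gamma$-invariant skew form $A$. For a root $\alpha$ and $y\in\h$ we have $A(\alpha,y)=A(s_\alpha\alpha,s_\alpha y)=-A(\alpha,y)$. The roots span $\h$, so $A=0$.

It follows that the functional dual to $1$ is a vacuum-like vector in the contragredient module. It defines a nonzero module map from $\W_\Gamma$ to its contragredient (see \cite{L1}, and \cite{KMP} for superalgebras with half-integral weights). This map is injective by simplicity, and bijective because the weight spaces are finite-dimensional. \qed

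Invariance means that, for $u$ of weight $h$,
\begin{equation}\label{inv}
(u_{(m)}v,w)=c\sum_{j\ge0}\frac1{j!}\big(v,(L_1^ju)_{(2h-2-m-j)}w\big),
\end{equation}
where $c\neq0$ depends only on $h$ and the parities.

\medskip
\noindent{\it Proof of Theorem \ref{main} (1) and (2):} The orthogonal complement of $\mathcal A$ in $\W_\Gamma$ is an $\mathcal A$-submodule that does not contain $1$. It vanishes by Lemma \ref{vacuum}, so $\mathcal A=\W_\Gamma$. Together with Propositions \ref{poly} and \ref{n4} this proves (1).

It remains to prove strong finite generation. For $0<r\le\infty$, let $Z_r$ be the span of all $u_{(-l)}w$ with $l\ge1$, $w\in\W_\Gamma$, and $u$ of weight $0<h\le r$. By (\ref{inv}), Lemma \ref{form} and induction on $h$,
\[
Z_r^\perp=\{v\in\W_\Gamma\mid u_{(m)}v=0\text{ whenever $u$ has weight $0<h\le r$ and }m\ge2h-1\}.
\]
Hence there is $M$ such that $Z_r^\perp\subset\mathcal K_M$ for all large $r$. By Lemma \ref{noeth} (2), $Z_r^\perp=Z_\infty^\perp$ for some finite $r$. So $Z_r=Z_\infty$, which contains every vector of positive weight. By induction on the weight, the finite-dimensional space of vectors of weight at most $r$ strongly generates $\W_\Gamma$. \qed

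\section{The Associated Variety}\label{s5}

In this section we show that $X_\Gamma:=X_{\W_\Gamma}$ is irreducible, and then identify it. Localization controls $X_\Gamma$ away from the fibre over $0\in Y$. That fibre is handled by the next lemma, a local version of the integrability theorem of Dong and Mason \cite{DM}.

\subsection{Irreducibility}

\begin{lemma}\label{comp}
Let $V$ be a vertex algebra with $R_V$ finitely generated. Suppose that $V$ contains $\mathfrak{sl}_2$ currents $E,H,F$ of level $k\notin\mathbb Z_{\ge0}$, and that $H_{(0)}$ is diagonalizable with integer eigenvalues. Then $E$ does not vanish identically on any irreducible component of $X_V$.
\end{lemma}

\noindent{\it Proof:} We use the decreasing filtration $\mathcal F^\bullet$ of Li \cite{L2}. It satisfies $\mathcal F^p=V$ for $p\le0$ and $\mathcal F^1=C_2(V)$. We have $u_{(m)}\mathcal F^p\subset\mathcal F^{p-m-1}$ for all $m$, and $u_{(m)}\mathcal F^p\subset\mathcal F^{p-m}$ for $m\ge0$. The algebra $\operatorname{gr}V$ is supercommutative, and it is generated by $R_V$ as a differential algebra.

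Suppose that a minimal prime $\mathfrak p$ of $R_V$ contains $E$. Minimal primes are stable under even derivations. So $H\in\mathfrak p$, and then $\{H,r\}\in\mathfrak p$ for all $r$. Thus $\mathfrak p$ contains every element of nonzero charge. Choose an even $g\in V$ of charge zero whose class lies in every minimal prime except $\mathfrak p$. Then the elements of $R_V$ of positive charge are nilpotent in $(\operatorname{gr}V)[g^{-1}]$. So are their derivatives, since the nilradical is stable under $\partial$.

Choose finitely many homogeneous generators $r_i$ of $R_V$, and a bound $q_0\ge1$ for their charges. In a nonzero monomial of $(\operatorname{gr}V)[g^{-1}]$, the number of factors $\partial^jr_i$ with positive charge and $j<q_0$ is at most a constant $M_0$. A monomial of charge $2m$ has at least $2m/q_0$ factors of positive charge, so its filtration degree is at least $2m-q_0M_0$. Fix $m>q_0M_0$, put $\gamma=g_{(-1)}$, and let
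\[
\widetilde{\mathcal F}^p=\{v\in V\mid\gamma^Nv\in\mathcal F^p\text{ for some }N\}.
\]
We have shown that every vector of charge $2m$ lies in $\widetilde{\mathcal F}^{m+1}$.

Next we check that $F_{(1)}\widetilde{\mathcal F}^p\subset\widetilde{\mathcal F}^{p-1}$. For $v\in\widetilde{\mathcal F}^p$,
\[
\gamma^NF_{(1)}v=\sum_j\binom Nj\big((\operatorname{ad}\gamma)^jF_{(1)}\big)\gamma^{N-j}v,
\]
and $(\operatorname{ad}\gamma)^jF_{(1)}$ is a sum of modes $u_{(l)}$ with $l\le1-j$. For $j>p$ these modes map $V$ into $\mathcal F^{p-1}$. For $j\le p$ and large $N$ we have $\gamma^{N-j}v\in\mathcal F^p$, and again the term lies in $\mathcal F^{p-1}$.

It follows that $\widetilde{\mathcal F}^1$ contains
\[
F_{(1)}^mE_{(-1)}^m1=m!\,k(k-1)\cdots(k-m+1)\,1\ne0 .
\]
So $g$ is nilpotent in $R_V$, which contradicts $g\notin\mathfrak p$. \qed

\begin{prop}\label{irr}
The variety $X_\Gamma$ is irreducible and dominates $Y$.
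\end{prop}

\noindent{\it Proof:} We use induction on $|\Gamma|$. The trivial group gives $\h\oplus\h^*$. Splitting off the tensor factor $\cS(\h^\Gamma)$, we may assume $\h^\Gamma=0$. Then every nonzero point of $\h$ has a proper stabilizer $\Gamma'$. By Lemma \ref{loc},
\[
X_\Gamma\times_YU\cong X_{\Gamma'}\times_{Y'}U .
\]
The right side is irreducible and dominates $U$. So the part of $X_\Gamma$ over the image of $U$ is irreducible and dominates $Y$. These images contain $Y^\circ$ and cover $Y\setminus\{0\}$. Hence exactly one component of $X_\Gamma$ is not contained in the fibre over $0$. The function $E$ vanishes on that fibre, so by Lemma \ref{comp} there is no other component. \qed

\subsection{Identification of the variety}

Let $\operatorname{ev}:\cS\to\cO(\h^\circ\times\h^*)$ set all variables except $x^i_0$ and $p_{i,-1}$ to zero. It identifies $(R_{\cS})_{\rm red}$ with the target. Put $\mathcal B=\operatorname{ev}(\W_\Gamma)$. By Lemma \ref{loc} for $\Gamma'=1$, an element of $R_{\W_\Gamma}$ killed by $\operatorname{ev}$ vanishes on the part of $X_\Gamma$ over $Y^\circ$. That part is dense by Proposition \ref{irr}. Hence $X_\Gamma=\operatorname{Spec}\mathcal B$.

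A vector of degree $r$ has order at most $r$, and $\operatorname{ev}$ retains only terms of order $r$. So Proposition \ref{poly} gives an inclusion of Poisson algebras
\begin{equation}\label{incl}
\mathcal B\subset\cO(\h\oplus\h^*)^\Gamma .
\end{equation}

\begin{prop}\label{variety}
The morphism $(\h\oplus\h^*)/\Gamma\to X_\Gamma$ is finite and bijective, and $X_\Gamma$ has finitely many symplectic leaves. If $n\le3$, then (\ref{incl}) is an equality.
\end{prop}

\noindent{\it Proof:} Identify $\h^*$ with $\h$. The Poisson algebra $\mathcal B$ contains $b^i(x)$ and $\operatorname{ev}(F)=-\frac12p_ip_i$. So it contains $b^i(x+tp)$ for all $t\in\C$, and also $b^i(p)$. The homogeneous functions $b^i(x),b^i(p)$ vanish together only at the origin, so the morphism is finite, and hence surjective. Suppose that $(x,p)$ and $(x',p')$ have the same image. For each $t$ there is $w_t\in\Gamma$ with $x'+tp'=w_t(x+tp)$. Some element occurs for two values of $t$, and it takes $(x,p)$ to $(x',p')$. This proves bijectivity.

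The points $(x,p)$ with a given stabilizer $\Gamma'$ form a connected open subset of the symplectic subspace $\h^{\Gamma'}\oplus\h^{\Gamma'}$. At such a point choose $t_1\ne t_2$ so that both $x+t_jp$ have stabilizer $\Gamma'$. The map $\h^{\Gamma'}\to Y$ is an immersion at these two points. So the differentials of the functions $b^i(x+t_jp)$ span the cotangent space of the subspace, and their Hamiltonian vector fields span its tangent space. The image of each of these finitely many strata thus lies in a single leaf.

The algebra $\cO(\h\oplus\h)$ is generated by the pluriharmonic polynomials as a module over the algebra generated by $x^ix^i$, $x^ip_i$ and $p_ip_i$. The Young diagrams of the $GL_2$-types of pluriharmonic polynomials have at most $n$ boxes in the first two columns \cite{KV}. For $n\le3$, their highest weight vectors therefore have degree at most one in $p$. The $\Gamma$-invariants of degree at most one in $p$ are generated over $\cO(Y)$ by $1$ and the $p_j\partial_jb^i$ \cite{So}, so they lie in $\mathcal B$. Since $\mathcal B$ is stable under $\mathfrak{sl}_2$, equality follows. \qed

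\section{BRST Cohomology and Super Yang-Mills Theory}\label{s6}

In this section $\Gamma$ is the Weyl group of a semisimple Lie algebra $\g$. We compute the BRST cohomology over the regular semisimple locus, and then use Lemma \ref{vacuum} to determine it on all of $\g$.

\subsection{The relative complex}

Let $\mathbf G$ be the adjoint group and $\mathbf T$ the maximal torus with Lie algebra $\h$. Choose a basis of $\g$ that is orthonormal for the Killing form and has purely imaginary structure constants $f_{abc}$. Denote the generators of $\Och(\g)$ by $X^a,P_a,B^a,C_a$, in place of $x,p,\theta,\eta$, and regard $B,C$ as the ghosts. The BRST differential is
\[
\mathsf Q=\big(C_a\mu_a-\tfrac12f_{abc}C_aC_bB^c\big)_{(0)},\qquad\mu_a=-f_{abc}X^bP_c .
\]
The relative complex is $\mathcal C=\cS(\g)^{\mathbf G}$, and $\mathbf V(\g)=H(\mathcal C,\mathsf Q)$.

Section \ref{s3}, applied to the trivial group acting on $\g$, gives an $N=4$ algebra in $\mathcal C$. It is generated by
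\[
E_\g=\tfrac12X^aX^a,\qquad G^-_\g=P_aB^a,\qquad\tilde G^-_\g=P_a\partial C_a .
\]
These are cocycles, by the total antisymmetry of $f_{abc}$ (see also \cite{BLL}).

\begin{lemma}\label{Vsimple}
$\mathbf V(\g)$ has a nondegenerate invariant form with $(1,1)=1$, and it is simple.
\end{lemma}

\noindent{\it Proof:} The Fock space $\cS(\g)$ has finite-dimensional weight spaces, weight zero space $\C1$, and a nondegenerate invariant form. The form stays nondegenerate on $\mathcal C$, because $\mathbf G$ is reductive. The derivation $\mathsf Q$ commutes with the Virasoro algebra and vanishes in weight zero. By (\ref{inv}) it is self-adjoint up to sign, so the form is nondegenerate on cohomology. A proper ideal is graded and hence orthogonal to $1$. By invariance it is orthogonal to everything, so it is zero. \qed

\subsection{Restriction to the regular semisimple locus}

The map $\tilde\g=\mathbf G/\mathbf T\times\h^\circ\to\g$, $(g\mathbf T,x)\mapsto\operatorname{Ad}(g)x$, is \'etale. So $\mathcal C$ is a subcomplex of $\mathcal C^\circ=\cS(\tilde\g)^{\mathbf G}$.

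Regard $x^i$ as a function on $\tilde\g$, and let $e_i$ be the corresponding basis of $\h$. The gradient $\xi_i=\nabla x^i$ equals $\operatorname{Ad}(g)e_i$, which is the vector field $\partial/\partial x^i$. The Hessian $A_i$ of $x^i$ vanishes on $\operatorname{Ad}(g)\h$ and acts on $\operatorname{Ad}(g)\g_\alpha$ by $\alpha(e_i)/\alpha(x)$. Since $\delta$ is proportional to the product of the positive roots,
\begin{equation}\label{traces}
\tr A_i=2\kappa_i,\qquad\tr(A_iA_j)=-2\kappa_{ij},\qquad\tr\big((\partial A_i)A_j\big)=-\partial\kappa_{ij}.
\end{equation}

\begin{prop}\label{qis}
There is a homomorphism of vertex algebras $\sigma:\cS\to\mathcal C^\circ$ that extends the inclusion of $\cO(\h^\circ)$ and satisfies
\[
\sigma(\theta^i)=B^a_0\xi^a_i,\qquad\sigma(\chi_i)=C_{a,-2}\xi^a_i,\qquad\sigma(p_i)=P_{a,-1}\xi^a_i-\partial\kappa_i .
\]
It takes values in cocycles and induces an isomorphism $\cS\cong H(\mathcal C^\circ,\mathsf Q)$.
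\end{prop}

\noindent{\it Proof:} Put $\tilde p_i=P_{a,-1}\xi_i^a$. Since $[\xi_i,\xi_j]=0$, Wick's theorem and (\ref{traces}) give
\[
\tilde p_i(z)\tilde p_j(w)\sim-\frac{\tr(A_i(z)A_j(w))}{(z-w)^2}\sim\frac{2\kappa_{ij}(w)}{(z-w)^2}+\frac{\partial\kappa_{ij}(w)}{z-w}.
\]
This is also the singular part of $\tilde p_i(z)\partial\kappa_j(w)+\partial\kappa_i(z)\tilde p_j(w)$. So the $\sigma(p_i)$ have regular OPEs with each other. The other relations of $\cS$ follow from $(\xi_i,\xi_j)=\delta_{ij}$ and $A_i\xi_j=0$.

Invariant functions are cocycles. So are the images of the other generators, because
\begin{equation}\label{desc}
\sigma(\theta^i)=G^-_{\g(0)}x^i,\qquad\sigma(\chi_i)=\tilde G^-_{\g(0)}x^i,\qquad\tilde p_i=G^-_{\g(1)}\sigma(\chi_i).
\end{equation}

To compute the cohomology we use an analogue of the filtration by parts in \cite{DS}. Give part $1$ to the $X_m$ with $m\ne0$ and to the modes of $C$. Give part $-1$ to the $P_m$ with $m\neq0$ and to the modes of $B$. Give part $0$ to $X_0$ and $P_0$. Define parts on $\cS$ in the same way. Then $\mathsf Q$ and $\sigma$ do not decrease the part. They preserve the \emph{twisted weight} $h-q/2$, and in each twisted weight only finitely many parts occur. So it suffices to treat their components of part zero.

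Restriction to $\{\mathbf T\}\times\h^\circ$ identifies $\mathcal C^\circ$ with the $\mathbf T$-invariants in the polynomial superalgebra over $\cO(\h^\circ)$ in the $\g$-valued variables $X_{-m}$, $P_{-m}$, $B_{(-m)}$, $C_{(-m-1)}$, for $m\ge1$. The terms of $\mathsf Q$ containing $C_{(-1)}$ or $B_{(0)}$ contribute nothing on the relative complex. The remaining terms of part zero are those containing $X_0$. Up to signs, they form the $\cO(\h^\circ)$-linear derivation
\[
B_{(-m)}\mapsto[x,P_{-m}],\qquad X_{-m}\mapsto[x,C_{(-m-1)}].
\]
Since $\operatorname{ad}x$ vanishes on $\h$ and is invertible on $\h^\perp$, this is a Koszul differential, whose cohomology is the polynomial superalgebra in the $\h$-components of the variables. The part zero component of $\sigma$ is an isomorphism onto that subalgebra. \qed

The map $\sigma$ is equivariant for the action of $\Gamma$ on $\tilde\g$ by deck transformations. Restriction therefore gives a homomorphism
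\[
\operatorname{res}:\mathbf V(\g)\to\cS^\Gamma\subset\Och(Y^\circ).
\]

\begin{lemma}\label{match}
The map $\operatorname{res}$ takes $E_\g,G^-_\g,\tilde G^-_\g$ to $E,G^-,\tilde G^-$.
\end{lemma}

\noindent{\it Proof:} This is clear for $E_\g$. Put $Z=\operatorname{res}(G^-_\g)-G^-$. For both terms, the mode of index $(0)$ takes $x^i$ to $\theta^i$ and kills $\theta^i$, and the higher modes kill both. So $Z$ commutes with all $x^i$ and $\theta^i$, and hence involves neither $p$ nor $\chi$. It is odd and has twisted weight two. Thus
\[
Z=u_{ij}\,\partial x^i\,\theta^j+v_j\,\partial\theta^j,\qquad u_{ij},v_j\in\cO(\h^\circ).
\]
By (\ref{fields}), $G^-_{(1)}\chi_i=p_i+\partial\kappa_i$ and $G^-_{(2)}\chi_i=2\kappa_i$. The same formulas hold for $\operatorname{res}(G^-_\g)$, by (\ref{desc}) and the equality $G^-_{\g(2)}\sigma(\chi_i)=\tr A_i$. Now $Z_{(2)}\chi_j=0$ gives $v_j=0$, and then $Z_{(1)}\chi_j=0$ gives $u_{ij}=0$.

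The map $\sigma$ intertwines the automorphisms $\rho$ of $\cS$ and $\cS(\tilde\g)$. So the identities just used remain true with $G^-,\theta,\chi$ replaced by $\tilde G^-,\chi,-\theta$, and the same argument applies to $\tilde G^-_\g$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{brst}:} By Lemma \ref{Vsimple} the map $\operatorname{res}$ is injective. By Lemma \ref{match} it identifies the two $N=4$ algebras. By the Chevalley restriction theorem it maps $\cO(\g)^{\mathbf G}$, which is the twisted weight zero space of $\mathbf V(\g)$, onto $\cO(Y)$. So Theorem \ref{main} (1) gives
\[
\W_\Gamma\subset\mathbf V(\g)\subset\Och(Y^\circ).
\]
The orthogonal complement $N$ of $\W_\Gamma$ in $\mathbf V(\g)$ is a $\W_\Gamma$-submodule. Suppose $N\neq0$. By Lemma \ref{vacuum} it contains a nonzero function. This function has twisted weight zero, so it lies in $\cO(Y)$. The same lemma now gives $1\in N$, contrary to $(1,1)=1$. Hence $N=0$, and $\mathbf V(\g)=\W_\Gamma$ because the weight spaces are finite-dimensional. \qed

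\medskip
\noindent{\it Proof of Theorem \ref{main} (3):} In view of Proposition \ref{variety}, it remains to prove equality in (\ref{incl}) when there is no factor of type $H_4$. We may assume that $\Gamma$ is irreducible and that $n\ge4$. Then $\Gamma$ is the Weyl group of some $\g$.

Define $\operatorname{ev}':\mathcal C^\circ\to\cO(\h^\circ\times\h)$ by setting all variables except $X_0,P_{-1}$ to zero, and restricting to $\{\mathbf T\}\times\h^\circ$ and $P_{-1}\in\h$. The derivation induced by $\mathsf Q$ on $R_{\Och(\tilde\g)}$ has image in the ideal generated by the odd elements and the $\mu_a$. Hence $\operatorname{ev}'$ kills coboundaries. Also $\operatorname{ev}'\circ\sigma=\operatorname{ev}$. By Theorem \ref{brst}, $\mathcal B$ is therefore the image under $\operatorname{ev}'$ of the cocycles of $\mathcal C$.

Regard $\cO(\g\oplus\g)$ as the space of polynomials in $X_0$ and $P_{-1}$. On this space $\mu_{a(m)}=0$ for $m\ge2$, and
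\[
\mu_{a(1)}=f_{abc}\frac{\partial^2}{\partial P_b\,\partial X^c}.
\]
Up to sign, this is the adjoint of multiplication by $\mu_a$ for the standard Hermitian product. So every $\mathbf G$-invariant polynomial orthogonal to the ideal $(\mu_a)$ is a cocycle. Every invariant polynomial is congruent to one of these modulo that ideal, and the $\mu_a$ vanish on $\h\oplus\h$. Thus $\mathcal B$ contains the image of the restriction map
\[
\cO(\g\oplus\g)^{\mathbf G}\to\cO(\h\oplus\h)^\Gamma .
\]
This map is surjective by a theorem of Joseph \cite{J}. \qed

\end{document}
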